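\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb R}
\def\Sph{\mathbb S}
\def\RP{{\mathbb R}P}
\def\SO{\mathsf{SO}}
\def\Or{\mathsf{O}}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\tr{\operatorname{tr}}
\newcommand{\de}{\mathrm{d}}
\numberwithin{equation}{section}

\begin{document}
\title[Immortal solutions of Ricci flow]{Immortal solutions of Ricci flow on the four-sphere and singular circle fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the spheres of dimension two and three every Ricci flow becomes singular in finite time. We show that this fails on the standard four-sphere, and fails for an open set of initial metrics. The solutions exist for all time with bounded curvature. After rescaling they collapse to a closed hyperbolic three-orbifold, and infinitely many orbifolds occur. The construction starts from the connection metrics on circle bundles which Bakas, Kong and Ni used to obtain collapsed ancient solutions. We take the base to be negatively curved and replace two fibers by Atiyah--Hitchin manifolds. The key step is to show that the standard four-sphere admits such fibrations. The same result holds on all connected sums of copies of $\Sph^2\times\Sph^2$.
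\end{abstract}

\maketitle

\section{Introduction}

A solution to Ricci flow is called immortal if it exists for all positive time. There is none on $\Sph^2$, where the area decreases at a constant rate. There is none on $\Sph^3$, by the finite extinction theorem of Perelman \cite{P} (see also Colding and Minicozzi \cite{CM}). To our knowledge it has remained open whether every Ricci flow on $\Sph^4$ becomes singular in finite time. In this paper we show that the answer is no.

There are several reasons to ask this question. The first is that finite extinction is the step which yields the Poincar\'e conjecture without any study of long-time behavior. A theory of four-dimensional Ricci flow through singularities is being developed with topological applications in view \cite{Bam,KO}, and one wants to know whether it will extinguish a homotopy sphere, at least for generic initial data. The second is that a positive answer would have excluded Einstein metrics of nonpositive scalar curvature on $\Sph^4$. The third concerns the long-time picture itself. In dimension three an immortal solution on a closed manifold has curvature $O(t^{-1})$ \cite{Bam3}, and its limit is governed by the geometric decomposition \cite{Lott,Lott2}. It is natural to ask how much of this control by topology survives in dimension four.

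The familiar immortal solutions on closed simply connected four-manifolds are the K\"ahler--Ricci flows on surfaces with nef canonical bundle \cite{TZ}. Deruelle and Ozuch \cite{DO} obtained immortal solutions by desingularizing four-dimensional orbifolds with Eguchi--Hanson spaces. Both constructions need second homology. Collapsing solutions on twisted principal bundles were studied by Lott \cite{Lott}, and their stability among invariant metrics by Knopf \cite{Kn}. A closed total space of such a bundle has zero Euler characteristic. None of these constructions applies to $\Sph^4$.

Our starting point is the work of Bakas, Kong and Ni \cite{BKN}. They vary the two scales of a connection metric $a\,\theta^2+b\,g$ on a circle bundle over a K\"ahler--Einstein manifold of positive scalar curvature, and find ancient solutions on which $a$ tends to a constant while $b$ grows linearly as $t\to-\infty$. When the Einstein constant is negative, the same regime occurs as $t\to+\infty$. In this regime the curvature of the connection is of lower order, so the ansatz remains an approximate solution for an arbitrary connection over an arbitrary negative Einstein base, even a connection with poles. We use it over a hyperbolic three-orbifold with isolated singular points, and close the bundle up over each of these points with the Atiyah--Hitchin manifold \cite{AH}.

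This use of the Atiyah--Hitchin manifold comes from physics, where it describes an orientifold plane \cite{Sen}. Foscolo \cite{Fo} used it, with other ALF spaces, to construct Ricci-flat metrics on the K3 surface collapsing to $T^3/\{\pm1\}$. For us the important feature is that it kills the local group of the orbifold point. The total space can therefore be simply connected although the base is hyperbolic.

In Section 3 we show that the standard $\Sph^4$ fibers in this way over infinitely many hyperbolic orbifolds. Section 4 describes the approximate solution, Section 5 treats the linearized equation, and Section 6 solves the Ricci flow. A Liouville theorem is left to the Appendix. The following result is a consequence of Theorem \ref{top} and Theorem \ref{flow}.

\begin{theorem}\label{main}
Let $M$ be the standard $\Sph^4$, or a connected sum of copies of $\Sph^2\times\Sph^2$. There are infinitely many pairwise non-isometric closed hyperbolic three-orbifolds $X$ with the following property. For a nonempty $C^3$-open set of smooth metrics on $M$, the Ricci flow $g(t)$ exists for all $t\ge0$ with uniformly bounded curvature, and $(M,\frac1{4t}g(t))$ converges to $X$ in the Gromov--Hausdorff sense as $t\to\infty$. Without rescaling, and with suitable base points, $(M,g(t))$ converges smoothly to a multiple of the Atiyah--Hitchin metric.
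\end{theorem}

These flows never meet a singularity. Hence {\it finite extinction fails on $\Sph^4$ for any notion of Ricci flow through singularities that agrees with the smooth flow while the latter exists, and it cannot be restored by a small perturbation of the initial metric.} The theorem also shows that the smooth structure does not determine the long-time limit, even up to finitely many possibilities.

In odd dimensions the ODE system of \cite{BKN}, combined with known Sasakian geometry, already gives immortal solutions on all standard spheres of dimension at least five (Example 2 of Section 6). We do not know whether $\mathbb CP^2$, or $\Sph^{2m}$ with $m\ge3$, carries an immortal solution.

\section{Preliminaries}

\subsection{}
Let $E\to(B,g)$ be a circle bundle with structure group $\Or(2)$. Let $\theta$ be a connection form with period $2\pi$, and let $F=\de\theta$. These forms are defined locally up to sign, so $g_{a,b}=a\,\theta^2+b\,g$ is a metric on $E$ for constants $a,b>0$. In an orthonormal frame with $e_0$ vertical, its Ricci curvature is \cite[Section 5]{BKN}
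\begin{equation}\label{ricci}
\begin{gathered}
\widetilde R_{00}=\frac{a}{4b^2}F_{ij}F_{ij},\qquad
\widetilde R_{i0}=\frac12\Big(\frac a{b^3}\Big)^{1/2}F_{ij,j},\\
\widetilde R_{ij}=\frac1bR_{ij}-\frac a{2b^2}F_{ik}F_{jk},
\end{gathered}
\end{equation}
where the right sides are computed with $g$. Likewise the full curvature tensor differs from that of $b\,g$ by terms of the form $ab^{-2}F*F$ and $(ab^{-3})^{1/2}\nabla F$.

If $g$ is K\"ahler of complex dimension $m$, with $\Ric=p\,g$ and $F=q\omega$, then the Ricci flow $\partial_tg_{a,b}=-2\Ric(g_{a,b})$ is the system
\begin{equation}\label{ode}
\frac{\de a}{\de t}=-mq^2\frac{a^2}{b^2},\qquad \frac{\de b}{\de t}=-2p+q^2\frac ab
\end{equation}
of \cite{BKN}, written in forward time. For $p<0$, $a$ decreases, $b\ge b(0)+2|p|t$, and $(\log a)'$ is integrable. So the solution is immortal, $a$ has a positive limit, and $b\sim2|p|t$.

\subsection{}\label{ssAH}
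Let $\mathsf V\subset\SO(3)$ be the diagonal subgroup, and let $\Or_i\cong\Or(2)$ be the stabilizer of the $i$-th coordinate axis. Put $L=\SO(3)/\mathsf V$. Each map $L\to\SO(3)/\Or_i=\RP^2$ is a circle bundle. Let $N$ be the closed disc bundle associated with the {\it first} one, so that $\partial N=L$. We write
$$\pi:L\to\SO(3)/\Or_3=\RP^2$$
for the {\it third} one. Let $\sigma_1,\sigma_2,\sigma_3$ be the standard left-invariant forms on $\SO(3)$. Then $\sigma_1^2+\sigma_2^2$ is the pullback by $\pi$ of the metric of curvature one, and $\pm2\sigma_3$ is a connection form for $\pi$. On $(0,\infty)\times L$ set
$$g_\infty=\de\rho^2+\rho^2(\sigma_1^2+\sigma_2^2)+4\sigma_3^2 .$$
This is a connection metric over the flat cone $(\R^3\setminus0)/\{\pm1\}$, and $|\nabla^i\Rm(g_\infty)|=O(\rho^{-3-i})$ as $\rho\to\infty$.

We use the following facts about the Atiyah--Hitchin manifold $(A,g_A)$, the centered moduli space of monopoles of charge two.
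\begin{enumerate}
\item[(A1)] It is a complete hyperk\"ahler four-manifold, equivariantly diffeomorphic to $N\cup([\rho_0,\infty)\times L)$ \cite{AH}.
\item[(A2)] On the end, up to terms which decay exponentially with all derivatives,
$$g_A=\Big(1-\frac2\rho\Big)\big(\de\rho^2+\rho^2(\sigma_1^2+\sigma_2^2)\big)+4\Big(1-\frac2\rho\Big)^{-1}\sigma_3^2$$
\cite{AH,GM}. In particular $|\nabla^i(g_A-g_\infty)|=O(\rho^{-1-i})$.
\item[(A3)] It has no nonzero $L^2$ harmonic two-form. Indeed the space of such forms on its double cover is spanned by a single form, which is odd under the deck transformation \cite{Hi}; see also \cite{HHM}.
\end{enumerate}
We extend $\rho$ to a smooth function on $A$ with $1\le\rho\le\rho_0$ on $N$.

\subsection{}
By a {\it singular circle fibration} of a closed four-manifold we mean a decomposition
$$M=E\cup N_1\cup\dots\cup N_m,\qquad m\ge1,$$
of the following kind. The piece $E$ is the total space of a circle bundle $\pi:E\to W$ with structure group $\Or(2)$. The base $W$ is a compact connected three-manifold whose boundary consists of $m$ projective planes. Each $N_j$ is a copy of $N$, attached by an isomorphism between $\pi:L\to\RP^2$ and the restriction of $E$ to a boundary component.

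Attaching cones $D^3/\{\pm1\}$ to $W$ gives a closed orbifold $X$ with $m$ isolated singular points, which we call the {\it base}. Its orientation cover $\widetilde X$ is a closed manifold.

\section{Singular circle fibrations of $\Sph^4$ over hyperbolic orbifolds}

\begin{theorem}\label{top}
Let $k\ge0$, and let $M$ be the connected sum of $\Sph^4$ with $k$ copies of $\Sph^2\times\Sph^2$. Then $M$ has singular circle fibrations over infinitely many pairwise non-isometric closed hyperbolic orbifolds, each with $2k+2$ singular points.
\end{theorem}

We start from an obvious fibration, and change its base by Dehn surgeries which do not change the total space.

\subsection{}
The group $\SO(3)$ acts by conjugation on the unit sphere $\Sph^4$ in the space of trace-free symmetric matrices. The principal isotropy group is $\mathsf V$, and the singular ones may be taken to be $\Or_1$ and $\Or_2$. Let $w$ be the rotation by a right angle about the third axis. It normalizes $\mathsf V$ and exchanges $\Or_1$ with $\Or_2$. Hence
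\begin{equation}\label{s4}
\Sph^4=N\cup\big(L\times[-1,1]\big)\cup_wN,
\end{equation}
where $w$ acts on $L$ from the right. This action is the half-turn in each fiber of $\pi$. Thus (\ref{s4}) is a singular circle fibration with $W=\RP^2\times[-1,1]$.

For $k>0$, choose $k$ disjoint small balls in the interior of $W$ and remove their preimages from $\Sph^4$. To the $j$-th boundary component attach, by the identity, another copy of $\Sph^4$ from which only the $j$-th preimage has been removed. Circles in $\Sph^4$ are unknotted, so each attached piece is $\Sph^2\times D^2$. The result is obtained from $\Sph^4$ by surgery on $k$ circles, and is therefore a connected sum of $k$ two-sphere bundles over $\Sph^2$. The spin structures of the pieces match, so it is $M$. We have obtained a singular circle fibration of $M$ whose base $X_0$ is a connected sum of $k+1$ suspensions of $\RP^2$.

\subsection{}
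The following construction is made in each of the $k+1$ summands. Let $D_0$ be the fiber of the disc bundle $N$ with boundary $\Or_1/\mathsf V$. The map $\pi$ sends $\partial D_0$ diffeomorphically onto a projective line $\ell\subset\RP^2$. Let $B\subset \RP^2$ be a small disc centered on $\ell$, with $B\times[-1,1]$ disjoint from the balls chosen above. Let $C\subset X_0$ be the union of the two cones and $B\times[-1,1]$, and let
$$M_C=N\cup\big(\pi^{-1}(B)\times[-1,1]\big)\cup_wN\subset M .$$
Corners are always smoothed. The surface $\partial C$ is a Klein bottle, and $\partial M_C$ is a circle bundle over it.

Suppose that a disc in $M$ has as its boundary a section of $\pi$ over a simple closed curve. We call the disc {\it well framed} if it has a nowhere zero normal field which is tangent to the fibers of $\pi$ along the boundary.

\begin{lemma}\label{disc}
There are disjoint, properly embedded, well framed discs $D,D'\subset M_C$ whose boundaries are sections over disjoint parallel two-sided curves $\lambda,\lambda'\subset\partial C$. The preimage $\widetilde C\subset\widetilde X_0$ is a solid torus, and $\lambda\cup\lambda'$ lifts to four parallel longitudes.
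\end{lemma}

\begin{proof}
Over $B$ the bundle is trivial, so the half-turn is isotopic to the identity through rotations. Hence $M_C$, with the circle bundle on its boundary, is the double of $N$ along the solid torus $\pi^{-1}(B)\subset\partial N$. Let $D$ be the double of $D_0$ along the arc $\partial D_0\cap\pi^{-1}(B)$. It is a disc. Its boundary is a section over the double $\lambda$ of the arc $\ell\setminus B$, which is a two-sided curve.

Along the arc $\partial D_0\setminus\pi^{-1}(B)$ choose a nonzero field tangent to the fibers of $\pi$. As the arc is contractible, this extends to a nowhere zero normal field on $D_0$. Doubling the field shows that $D$ is well framed. Push $D$ off itself along a complementary normal field to obtain $D'$. Along $\partial D$ this second field projects to a field transverse to $\lambda$, so $\partial D'$ is a section over a parallel curve $\lambda'$.

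Finally, $\widetilde C$ consists of two balls joined by two one-handles, and each lift of $\lambda$ runs once over each handle.
\end{proof}

Let $Y$ be the complement in $X_0$ of the interiors of the $k+1$ sets $C$. It is a compact connected three-manifold bounded by Klein bottles. For each $C$ choose a proper arc $\alpha\subset Y$ from $\lambda$ to $\lambda'$.

We use the following theorem of Myers \cite{My}. In a compact connected three-manifold, orientable or not, with no spheres or projective planes in its boundary, any nonempty proper one-manifold is homotopic relative to its endpoints to one whose exterior is Haken, $P^2$-irreducible, boundary-irreducible, anannular and atoroidal. We choose the disjoint arcs $\alpha$ in this way. The boundary components of their exterior $Y'$ have Euler characteristic $-2$. By Thurston's hyperbolization theorem \cite{Th}, $Y'$ has a hyperbolic metric with totally geodesic boundary.

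Let $P\subset Y$ be the union of short collar annuli on $\lambda$ and $\lambda'$ with a thin band along $\alpha$. It is a pair of pants. Its third boundary curve is a knot $\gamma$ in the interior of $Y$. Since $\lambda$ and $\lambda'$ generate $H_1(P)$, the surface $P$ is two-sided and the circle bundle is orientable over it.

For an integer $q$, perform $1/q$ Dehn surgery on each of the $k+1$ knots $\gamma$, with the longitude determined by $P$. Call the resulting orbifold $X_q$.

\begin{lemma}\label{surgery}
If $q$ is even, then $M$ has a singular circle fibration with base $X_q$.
\end{lemma}

The use of an embedded disc to undo a surgery on a torus is familiar from Gompf \cite{Go}, where the disc has framing $\pm1$. Here the framing is zero, and the surgery becomes an iterated Gluck twist.

\begin{proof}
The surface $P$ retracts by deformation onto $\lambda\cup\alpha\cup\lambda'$. So the sections $\partial D$ and $\partial D'$ extend to a section $\widehat P$ over $P$. The union $D\cup D'\cup\widehat P$ is an embedded disc, which meets the torus $\pi^{-1}(\gamma)$ only along its boundary. The fiber direction is a nowhere zero normal field on $\widehat P$. By Lemma \ref{disc} the disc is therefore well framed.

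Let $U$ be the preimage of a thin tubular neighborhood of $\gamma$. On $\partial U$ use angles $(\mu,l,\psi)$ along the meridian, the longitude and the fiber. We trivialize the bundle $U$ so that the disc meets $\partial U$ in the circle $\mu=\psi=0$. Let $\beta:\mathsf S^1\to\mathsf S^1$ have degree one and vanish near $\mu=0$. Remove $U$ and glue it back by
$$\phi(\mu,l,\psi)=(\mu,l+q\beta(\mu),\psi).$$
This is a bundle map covering the gluing map of the Dehn surgery. Doing this for every $\gamma$ gives a manifold with a singular circle fibration over $X_q$. We must show that it is $M$.

Let $U^+$ be the union of $U$ with a thin neighborhood of the disc. As the disc is well framed, $U^+=U\cup(B'\times D^2)$, where $B'$ is a small disc about the origin of the $(\mu,\psi)$-torus and $\partial D^2$ is identified with the $l$-circle. Let $\Sigma$ be that torus with the interior of $B'$ removed. Then
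$$\partial U^+=(\Sigma\times\partial D^2)\cup(\partial\Sigma\times D^2)=\partial(\Sigma\times D^2).$$
Since $\phi$ is the identity on $B'\times\partial D^2$, our operation amounts to removing $U^+$ and gluing it back by
$$\Phi(x,z)=\big(x,e^{\sqrt{-1}q\beta(x)}z\big),\qquad (x,z)\in\partial(\Sigma\times D^2).$$
Any homotopy of the map $\beta:\Sigma\to\mathsf S^1$, which need not fix the boundary values, induces an isotopy of $\Phi$. The class of $\beta$ is dual to a proper arc $c\subset\Sigma$. So we may assume that $\beta$ vanishes outside a strip $c\times[0,1]$ and equals $2\pi\tau$ on $c\times\{\tau\}$. Then $\Phi$ is supported in $\partial(c\times D^2)\times[0,1]=\Sph^2\times[0,1]$, where it is given by the loop of rotations through the angles $2\pi q\tau$. For $q$ even this loop is contractible in $\SO(3)$, so $\Phi$ is isotopic to the identity.

The sets $U^+$ belonging to different knots are disjoint, and the lemma follows.
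\end{proof}

\subsection{}
Each $\gamma$ lifts to two curves in $\widetilde X_0$. Denote all these lifts by $\gamma_i$, and the exterior of their union by $\Omega$.

\begin{lemma}\label{hyp}
The interior of $\Omega$ has a complete hyperbolic metric of finite volume.
\end{lemma}

\begin{proof}
Let $H\subset\widetilde X_0$ be the preimage of the union of the sets $C\cup(P\times[-1,1])$, and let $S=\partial H$. The closure of the complement of $H$ is the orientation cover $\widetilde Y'$ of $Y'$. It is compact and hyperbolic with totally geodesic boundary. So it is irreducible, its boundary is $\pi_1$-injective, it has no $\pi_1$-injective torus, and every properly embedded $\pi_1$-injective annulus in it is parallel into $S$.

Let $A_i=\gamma_i\times[-1,1]\subset S$, and let $S_0$ be the complement in $S$ of the interiors of these annuli. Then $\Omega$ is obtained by gluing $H$ to $\widetilde Y'$ along $S_0$.

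A component of $H$ is a solid torus with two thickened pairs of pants attached along four longitudes. It is a handlebody of genus three. Its fundamental group has a free basis $x,y_1,y_2$ in which its two curves $\gamma_i$ are conjugate to words $x^{\pm1}y_ix^{\pm1}y_i^{-1}$. Hence each $\gamma_i$ is nontrivial and is not a proper power, and no two of them are freely homotopic in $H$, with either orientation.

We claim that $S_0$ is $\pi_1$-injective on both sides. In $\widetilde Y'$ this holds because it is an essential subsurface of $S$. For the other side, give the pairs of pants hyperbolic metrics with geodesic boundary curves of length one. A component of $H$ is homotopy equivalent to the nonpositively curved complex obtained by gluing the four longitudinal boundary curves of its two pairs of pants to one circle. The surface $S_0$ consists of copies of the pairs of pants joined by annuli, and each annulus joins two different ones of those four curves. After the annuli are collapsed, $S_0$ therefore maps to the complex by a locally isometric embedding. Such a map is $\pi_1$-injective \cite[II.4.14]{BH}.

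It follows that $\Omega$ is irreducible and that $\pi_1(\widetilde Y')$ injects into $\pi_1(\Omega)$. Thus $\Omega$ contains a closed incompressible surface of genus three. As $\partial\Omega\ne\emptyset$, it is not Seifert fibered. By \cite{Th} it remains to show that an embedded incompressible torus $\mathcal T\subset\Omega$ is parallel to the boundary.

Isotope $\mathcal T$ to meet $S_0$ transversely in as few circles as possible. Neither side contains an incompressible torus, so there is at least one circle. The circles cut $\mathcal T$ into $\pi_1$-injective annuli, none of which is parallel into $S_0$. Each annulus on the side $\widetilde Y'$ is therefore parallel to an annulus of $S$ containing some $A_i$, and necessarily exactly one. In particular every circle is parallel in $S$ to some $\gamma_i$.

Now let $\mathcal A$ be one of the annuli in $H$. Its two boundary curves are parallel to the same $\gamma_i$, so they bound an annulus $\mathcal A'\subset S$. The closed surface $\mathcal A\cup\mathcal A'$ lies in a handlebody, so it is a torus and bounds a region there. Since $\mathcal A$ is $\pi_1$-injective, so is the region. Its fundamental group is then free, and it is a solid torus. As $\gamma_i$ is not a proper power, $\mathcal A$ winds once around this solid torus and is parallel to $\mathcal A'$. By minimality $\mathcal A'$ contains $A_i$.

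Thus on either side the annuli surrounding a given $A_i$ are nested. The innermost one on each side is bounded by the nearest circle to the left of $A_i$ and the nearest to the right. These two annuli make up $\mathcal T$, which is therefore parallel to the boundary torus around $\gamma_i$.
\end{proof}

\noindent{\sl Proof} (of Theorem \ref{top}).
The manifold $\widetilde X_q$ is a Dehn filling of $\Omega$, and all the slopes tend to infinity with $q$. By Lemma \ref{hyp} and the hyperbolic Dehn surgery theorem \cite{Th}, $\widetilde X_q$ is hyperbolic for large $q$, and the length of its shortest closed geodesic tends to zero. So infinitely many isometry types occur among even $q$. A smooth action of a finite group on a closed hyperbolic three-manifold is smoothly conjugate to an isometric one \cite{DL}. Applied to the deck involution, this shows that $X_q$ is a hyperbolic orbifold. Lemma \ref{surgery} completes the proof. \qed

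\section{Approximate solutions via connection metrics}

From now on $M$ is any closed four-manifold with a singular circle fibration over a hyperbolic orbifold $(X,g_X)$ of curvature $-1$. The constants $C$ do not depend on $t$, nor on the starting time $T$ introduced below.

Let $X^*$ be the regular part of $X$. Fix a small $\epsilon>0$ and a smooth positive function $s$ on $X^*$ which is the distance to the singular set on the $\epsilon$-neighborhood of that set, and is at least $\epsilon$ elsewhere. Every diffeomorphism of $\RP^2$ is isotopic to the identity. So we may extend $E$ over $X^*$ in such a way that over each punctured $\epsilon$-ball
$$E=(0,\epsilon)\times L,\qquad g_X=\de s^2+\sinh^2\!s\,(\sigma_1^2+\sigma_2^2).$$
Choose any connection $\theta$ on $E$ which equals $\pm2\sigma_3$ over these balls. Then $|\nabla^iF|_{g_X}\le C_is^{-2-i}$. The asymptotics of (\ref{ode}) for Einstein constant $-2$ suggest the metric
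$$g_E(t)=\theta^2+4t\,g_X .$$

For large $t$, glue a copy of $\{\rho<2\epsilon\sqrt t\}\subset A$ to each end of $\{2\sqrt t\,s>\rho_0\}\subset E$ by the rule $\rho=2\sqrt t\,s$. The result $M_t$ is diffeomorphic to $M$. Let $r$ be the function on $M_t$ which is $\rho$ on the copies of $A$ and $2\sqrt t\,s$ on $E$. Thus $1\le r\le C\sqrt t$. Fix a cutoff function $\chi_0$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put
$$\chi=\chi_0(t^{-1/3}r),\qquad \hat g(t)=\chi\,g_A+(1-\chi)\,g_E(t).$$

On the space-time $\bigcup_tM_t$ let $\partial_t^A$ and $\partial_t^E$ be the time directions which fix the points of $A$ and of $E$, respectively. On the overlap $\partial^E_t=\partial_t^A+\frac\rho{2t}\partial_\rho$. We identify all the $M_t$ with $M$ by the flow of
$$\partial_t=\chi\,\partial_t^A+(1-\chi)\,\partial_t^E .$$

\begin{lemma}\label{error}
The error $e=\partial_t\hat g+2\Ric(\hat g)$ vanishes where $r<t^{1/3}$. For all $i,j\ge0$,
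$$|\nabla^i\partial_t^je|\le C_{ij}r^{-3-i-2j},\qquad
|\nabla^i\partial_t^j\Rm|+|\nabla^i\partial_t^{j+1}\hat g|\le C_{ij}r^{-2-i-2j}.$$
Moreover $|\nabla r|+r|\partial_tr|\le C$.
\end{lemma}

\begin{proof}
Where $r<t^{1/3}$ the metric is the static Ricci-flat metric $g_A$, and (A2) applies.

Where $r>2t^{1/3}$ we use (\ref{ricci}) with $a=1$ and $b=4t$. The terms $\partial_t(4t\,g_X)$ and $2\Ric(g_X)$ cancel. The remaining terms of $e$ have size $t^{-2}|F|^2_{g_X}=O(r^{-4})$ and $t^{-3/2}|\nabla F|_{g_X}=O(r^{-3})$. The curvature of $4t\,g_X$ and the tensor $\partial_t\hat g$ are $O(t^{-1})$, and $t^{-1}\le Cr^{-2}$.

In the remaining region $t^{-1}$ is comparable to $r^{-3}$. There
$$g_E=\de\rho^2+4t\sinh^2\Big(\frac\rho{2\sqrt t}\Big)(\sigma_1^2+\sigma_2^2)+4\sigma_3^2=g_\infty+O(\rho^2/t).$$
Together with (A2) this gives $|\nabla^i(\hat g-g_\infty)|\le C_ir^{-1-i}$, so $\Rm=O(r^{-3})$. Both $\partial_t^A\hat g$ and the Lie derivative of $\hat g$ along $(1-\chi)\frac\rho{2t}\partial_\rho$ are $O(t^{-1})$.

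In all these expressions a spatial derivative gains a factor $r^{-1}$, and a time derivative gains a factor $t^{-1}$. The bounds for $r$ are immediate.
\end{proof}

\section{The linearized equation}

Let $\mu_1>0$ be the first nonzero eigenvalue of the Laplacian on functions on $X$. Fix
$$0<\delta<\min\Big\{\frac15,\frac{\mu_1}4\Big\},\qquad \varpi=(\sqrt t\,r)^{-\delta}.$$

We work on a time interval $[T,T']$ with $2T\le T'\le\infty$. Given $(x,t)$, pull $\hat g$ back by the exponential map of $\hat g(t)$ to the ball of radius $\kappa r(x,t)$ in $T_xM$. Restrict to the times in $[T,T']$ within $\kappa^2r(x,t)^2$ of $t$, and rescale parabolically by $r(x,t)$. For a small fixed $\kappa$, Lemma \ref{error} shows that the metrics in these charts are uniformly equivalent to the Euclidean one and uniformly bounded with all derivatives. Also $r$ and $\varpi$ vary by bounded factors in each chart. No bound on the injectivity radius is needed.

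For a symmetric two-tensor $h$, rescaled in the same way as the metric, let $|h|_{j;x,t}$ be its parabolic H\"older norm of order $j+\frac12$ in this chart. Set
$$\|h\|_2=\sup\varpi^{-1}|h|_{2;x,t},\qquad \|\varphi\|_0=\sup r^2\varpi^{-1}|\varphi|_{0;x,t}.$$
Let $\|\cdot\|_*$ be the spatial analogue of $\|\cdot\|_2$ at time $T$. Since $t^{\delta/2}r^{\delta-1}\le t^{-1/6}$ for $r\ge t^{1/3}$, Lemma \ref{error} gives
\begin{equation}\label{esmall}
\|e\|_0\le CT^{-1/6}.
\end{equation}

One mode does not decay, namely the length of the fiber. To handle it we introduce the following tensors at time $T$:
$$Z_0=T^{-\delta}(1-\chi)\,\theta^2,\qquad Z_1=T^{-\delta}\hat g(T).$$
They satisfy $\|Z_j\|_*\le C$, and
\begin{equation}\label{Z}
\varpi^{-1}|Z_j|\le C\big(r/\sqrt T\big)^\delta .
\end{equation}
Let $\Delta_L$ be the Lichnerowicz Laplacian of $\hat g(t)$.

\begin{proposition}\label{linear}
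Let $T$ be large. For any $\varphi$ on $M\times[T,\infty)$ and any $h_0$ on $M$ with finite norms, there is a unique pair $(h,c)$, with $\|h\|_2<\infty$ and $c\in\R$, such that
\begin{equation}\label{lin}
(\partial_t-\Delta_L)h=\varphi,\qquad h(T)=h_0+cZ_0 .
\end{equation}
It satisfies
\begin{equation}\label{est}
\|h\|_2+|c|\le C\big(\|\varphi\|_0+\|h_0\|_*\big).
\end{equation}
For the data $\varphi=0$ and $h_0=Z_1$, we have $c\to-1$ as $T\to\infty$.
\end{proposition}

The proof is a blow-up argument with three regions, patterned on that of Brendle and Kapouleas \cite{BK}.

\begin{proof}
Fix a point $x_0\in E$. We first prove (\ref{est}) for solutions of (\ref{lin}) with finite norm on $[T,T']$, uniformly in $T'$. When $T'<\infty$ we impose the condition
\begin{equation}\label{side}
h(e_0,e_0)=0\quad\text{at }(x_0,T'),
\end{equation}
where $e_0$ is a unit vertical vector.

Evaluating at $(x_0,T)$ gives $|c|\le C(\sup\varpi^{-1}|h|+\|h_0\|_*)$. The local Schauder estimates, in the interior and up to the initial time, then give
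\begin{equation}\label{schauder}
\|h\|_2+|c|\le C\big(\sup\varpi^{-1}|h|+\|\varphi\|_0+\|h_0\|_*\big).
\end{equation}
So if the estimate fails, there are solutions $(h_i,c_i)$ on $[T_i,T_i']$ with
$$T_i\to\infty,\qquad \sup\varpi^{-1}|h_i|=1,\qquad \|\varphi_i\|_0+\|h_{0,i}\|_*\to0 .$$
By (\ref{schauder}), $\|h_i\|_2$ and $c_i$ are bounded. Choose $(x_i,t_i)$ with $\varpi^{-1}|h_i|\ge\frac12$, and put $r_i=r(x_i,t_i)$. We pass to subsequences freely. The H\"older bounds ensure that each limit below is nonzero, and is continuous up to the initial and final times when these are finite.

\smallskip
{\it Case 1: $r_i$ is bounded.} Translate $t_i$ to $0$ and divide $h_i$ by $\varpi(x_i,t_i)$. We obtain a solution of $\partial_\tau h=\Delta_Lh$ on the static manifold $A$, with $|h|\le C\rho^{-\delta}$ and $h\not\equiv0$ at $\tau=0$. It is defined from the time $\tau_0=\lim(T_i-t_i)\in[-\infty,0]$ on. If $\tau_0$ is finite, then $h(\tau_0)=0$ by (\ref{Z}), and $h=0$ by the maximum principle for bounded solutions. If $\tau_0=-\infty$, then $h=0$ by Proposition \ref{liouville}. Both are contradictions.

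\smallskip
{\it Case 2: $r_i\to\infty$ and $r_i^2/t_i\to0$.} Translate $t_i$ to $0$, rescale parabolically by $r_i$, and divide by $\varpi(x_i,t_i)$. Where $r$ is comparable to $r_i$ we have $\hat g=g_\infty+O(r^{-1}+r^2/t)$, and the field $\partial_t-\partial_t^A$ tends to zero after rescaling. Pass to the double cover of the base and unwrap the fibers locally. The metrics then converge to the static flat metric on $(\R^3\setminus0)\times\R$.

The lifts of $h_i$ are periodic along the fibers, with periods tending to zero, so their limit is invariant along the fibers. Take components in the frame formed by $e_0$ and the horizontal lifts of the Cartesian fields. They converge to solutions $u$ of the heat equation on $\R^3\setminus0$ with $|u|\le C|x|^{-\delta}$. They are defined from some time $\tau_0\in[-\infty,0]$ on, and by (\ref{Z}) they vanish at $\tau_0$ if it is finite. In particular $\tau_0<0$.

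Cutting off a test function at distance $\eta$ from the origin causes an error $O(\eta^{1-\delta})$. So $u$ solves the heat equation across the origin, and $u(0)=e^{|\tau|\Delta}u(\tau)$ for $\tau_0<\tau<0$. Let $\tau\to\tau_0$. If $\tau_0$ is finite, dominated convergence gives $u(0)=0$. Otherwise the same follows from $e^{|\tau|\Delta}|x|^{-\delta}\le C|\tau|^{-\delta/2}$. This is again a contradiction.

\smallskip
{\it Case 3: $r_i^2/t_i$ is bounded away from zero.} Rescale the metric and the time by $t_i^{-1}$, and multiply the rescaled $h_i$ by $t_i^\delta$. The time intervals converge to an interval containing $1$, with endpoints
$$t_-=\lim T_i/t_i\in[0,1],\qquad t_+=\lim T_i'/t_i\in[1,\infty],\qquad t_-<t_+ .$$
Over compact subsets of $X^*$ the rescaled metrics are $t_i^{-1}\theta^2+4t\,g_X$. With the fibers unwrapped locally, they converge to $\de z^2+4t\,g_X$. As before the limit tensor is independent of $z$. Write it as
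$$h=t\,b+\xi\otimes\de z+\de z\otimes\xi+u\,\de z^2 .$$
Here $b$ is a symmetric two-tensor on $X^*$, $u$ is a function, and $\xi$ is a one-form with values in the flat line bundle of fiber orientations. All norms and operators now refer to $g_X$. We have
\begin{equation}\label{bulkbound}
|b|+t^{-1/2}|\xi|+|u|\le Ct^{-\delta}s^{-\delta}.
\end{equation}
The Lichnerowicz Laplacian of $g_X$ is $b\mapsto\Delta b+6b-2(\tr b)g_X$. So the limit equation splits into
\begin{align*}
4t\,\partial_tb&=\Delta b+2b-2(\tr b)\,g_X,\\
4t\,\partial_t\xi&=-(\de\de^*+\de^*\de)\xi,\\
4t\,\partial_tu&=\Delta u .
\end{align*}
By the cutoff argument of Case 2, applied in orbifold charts, the solutions extend smoothly to $X$ for $t_-<t<t_+$.

The trace of $b$ satisfies $4t\,\partial_t\tr b=(\Delta-4)\tr b$. For the trace-free part $b^\circ$ we use Koiso's identity \cite{Ko}, which in curvature $-1$ and dimension three reads
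$$\int_X|\nabla b^\circ|^2=\int_X\Big(\frac12|\nabla_ib^\circ_{jk}-\nabla_jb^\circ_{ik}|^2+|\operatorname{div}b^\circ|^2+3|b^\circ|^2\Big).$$
The mean value $\bar u$ of $u$ is constant in time, and the three quantities
$$t^{1/4}\|b\|_{L^2},\qquad \|\xi\|_{L^2},\qquad t^{\mu_1/4}\|u-\bar u\|_{L^2}$$
are nonincreasing.

All three tend to zero as $t\to t_-$. For $t_-=0$ this follows from (\ref{bulkbound}) and the choice of $\delta$. For $t_->0$ it follows by dominated convergence, since $h(t_-)$ is the limit of the terms $c_iZ_0$ and hence a constant multiple of $\de z^2$. Therefore $h=\bar u\,\de z^2$. Finally $\bar u=0$, by (\ref{bulkbound}) if $t_+=\infty$ and by (\ref{side}) if $t_+<\infty$. This contradiction proves the estimate.

\smallskip
The case $T'=\infty$ gives uniqueness. For existence let $T'<\infty$. By the estimate, the solution with $\varphi=0$, $h_0=0$ and $c=1$ does not satisfy (\ref{side}). Hence for any data there is a value of $c$ for which the solution of (\ref{lin}) does satisfy (\ref{side}). Now let $T'\to\infty$ and use (\ref{est}).

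For the last assertion, take any sequence $T_i\to\infty$ along which the bounded numbers $c$ converge to some $c_\infty$. Form the limit of Case 3 with $t_i=T_i$. At $t=1$ we have $u=1+c_\infty$. Since $\bar u$ is constant and tends to zero as $t\to\infty$, we get $c_\infty=-1$.
\end{proof}

\section{Immortal solutions on singular circle fibrations}

\begin{theorem}\label{flow}
Let $M$ be a closed four-manifold with a singular circle fibration over a hyperbolic orbifold $(X,g_X)$. For a nonempty $C^3$-open set of smooth initial metrics, the Ricci flow $g(t)$ on $M$ is immortal and has uniformly bounded curvature. As $t\to\infty$, $(M,\frac1{4t}g(t))$ converges to $(X,g_X)$ in the Gromov--Hausdorff sense. There are points $x_t$ such that $(M,g(t),x_t)$ converges smoothly to $A$ with a constant multiple of $g_A$.
\end{theorem}

\begin{proof}
For $g=\hat g+h$ let $V^k=g^{ij}(\Gamma^k_{ij}-\hat\Gamma_{ij}^k)$. The Ricci--DeTurck equation $\partial_tg=-2\Ric(g)+\mathcal L_Vg$ takes the form
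\begin{equation}\label{rdt}
(\partial_t-\Delta_L)h=Q(h)-e .
\end{equation}
Here $Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h$, with coefficients depending smoothly on $h$ for $|h|\le\frac12$. Since $\varpi\le T^{-\delta/2}$, on any fixed ball of the norm $\|\cdot\|_2$ and for $T$ large we have
\begin{equation}\label{Q}
\|Q(h)-Q(h')\|_0\le CT^{-\delta/2}\big(\|h\|_2+\|h'\|_2\big)\|h-h'\|_2 .
\end{equation}

Let $C_0$ be the constant in (\ref{est}). Fix $K$, independent of $T$, with $K\ge\|Z_1\|_*+1$. Given $h_0$ with $\|h_0\|_*\le K$, map $h$ to the solution of (\ref{lin}) with $\varphi=Q(h)-e$. By (\ref{esmall}), (\ref{est}) and (\ref{Q}), for $T$ large this map is a contraction of the ball $\|h\|_2\le2C_0K$. Its fixed point solves (\ref{rdt}) on $[T,\infty)$, with
$$h(T)=h_0+c(h_0)Z_0 .$$
The number $c(h_0)$ depends continuously on $h_0$. If $c_{\rm lin}(h_0)$ denotes the constant of Proposition \ref{linear} for $\varphi=0$, then
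\begin{equation}\label{clin}
|c(h_0)-c_{\rm lin}(h_0)|\le C\big(T^{-1/6}+T^{-\delta/2}\big).
\end{equation}

We remove the term $c(h_0)Z_0$ by scaling. Let $g_0=\hat g(T)+f$ be smooth, with $\|f\|_*<\eta=\min\{\frac12,\frac1{8C_0}\}$. For $z\in[-1,1]$ we have
$$(1+zT^{-\delta})\,g_0=\hat g(T)+h_0(z),\qquad h_0(z)=zZ_1+(1+zT^{-\delta})f,$$
and $\|h_0(z)\|_*\le K$. By linearity of $c_{\rm lin}$, (\ref{est}) and (\ref{clin}),
$$|c(h_0(z))+z|\le|c_{\rm lin}(Z_1)+1|+\frac14+C\big(T^{-1/6}+T^{-\delta/2}\big).$$
By the last assertion of Proposition \ref{linear} we can fix $T$ so that the right side is less than $1$. Then $c(h_0(z))$ changes sign on $[-1,1]$, so it vanishes for some $z$.

Thus a constant multiple of $g_0$ is the initial value of a solution $\hat g+h$ of the Ricci--DeTurck equation on $[T,\infty)$. This solution is smooth by parabolic regularity. Pulling it back by the flow of $-V$ gives a Ricci flow. After a time translation and a parabolic rescaling, this is the Ricci flow starting from $g_0$. The condition $\|g_0-\hat g(T)\|_*<\eta$ is open in $C^3$.

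The remaining assertions are unaffected by these changes, so we check them for $\hat g+h$. In the charts of Section 5, $h$ and its first two derivatives are $O(t^{-\delta/2})$. Hence $|\Rm|\le Cr^{-2}\le C$. For the metric $\frac1{4t}\hat g$, each component of $\{r\le2t^{1/3}\}$ has diameter $O(t^{-1/6})$. The rest of $M$ is a Riemannian submersion, with fibers of length $\pi t^{-1/2}$, onto the complement in $X$ of balls of radius $t^{-1/6}$. This gives the Gromov--Hausdorff limit. Finally $\hat g=g_A$ on $\{r<t^{1/3}\}$, and $h\to0$ on compact subsets of $A$, with all derivatives by interior estimates.
\end{proof}

{\bf Example 1.} By Theorem \ref{top}, Theorem \ref{flow} applies to $\Sph^4$ and to the connected sums of copies of $\Sph^2\times\Sph^2$, with $X=X_q$ for every large even $q$. This proves Theorem \ref{main}. The open sets belonging to non-isometric orbifolds are disjoint, even modulo scaling and diffeomorphisms. Since $g_A$ is not flat, $t\max|\Rm|\to\infty$ along all these solutions.

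\smallskip
{\bf Example 2.} In dimension $2m+1\ge5$ no gluing is needed. Let $a_0,\dots,a_m$ be distinct large odd primes with product $d$. Let $a_{m+1}=1+jd$, where $j$ is a positive multiple of $8|bP_{2m+2}|$. The link of $\sum z_i^{a_i}=0$ is a homotopy sphere, and the criteria in \cite{Br} show that it is standard. Indeed, for $m$ even the monodromy has odd order, so the Alexander polynomial has the value $\pm1$ at $-1$. For $m$ odd the signature of the Milnor fiber is the sum of $(-1)^{\lfloor\sum x_i/a_i\rfloor}$ over the integers $0<x_i<a_i$. For fixed $x_0,\dots,x_m$ the two signs occur $jn$ and $j(d-n)$ times, for some integer $n$. So the signature is divisible by $j$.

Since $\sum1/a_i<1$, the link carries a Sasakian structure whose transverse metric is K\"ahler--Einstein with negative constant \cite{BGM}. The computation leading to (\ref{ode}) is local, so it gives an immortal solution on $\Sph^{2m+1}$. We make no claim about the stability of these solutions.

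\section{Appendix: a Liouville theorem on the Atiyah--Hitchin manifold}

\begin{proposition}\label{liouville}
Let $0<\delta<1$. If a symmetric two-tensor $h$ solves $\partial_\tau h=\Delta_Lh$ on $A\times(-\infty,0]$ and $|h|\le C\rho^{-\delta}$, then $h=0$.
\end{proposition}

\begin{proof}
First let $0\le v\le C\rho^{-\delta}$ be an ancient subsolution of the scalar heat equation. By the maximum principle, $v\le Ce^{\sigma\Delta}\rho^{-\delta}$ for every $\sigma>0$. The manifold $A$ is Ricci-flat with infinite volume, so the mass of its heat kernel on any compact set tends to zero as $\sigma\to\infty$. Since $\rho^{-\delta}\to0$ at infinity, $v=0$. In particular $\tr h=0$.

Let $I_1,I_2,I_3$ be the parallel complex structures, with self-dual K\"ahler forms. The trace-free tensor $h$ can be written uniquely as $\sum_a\eta_a(I_a\cdot,\cdot)$ with $\eta_a$ anti-self-dual. This parallel isomorphism commutes with $\Delta_L$. So each $\eta=\eta_a$ solves the Hodge heat equation, and so does the one-form $\de^*\eta$. As $\Ric=0$, the function $|\de^*\eta|$ is a subsolution of the scalar heat equation. It is $O(\rho^{-\delta})$ by interior estimates, so it vanishes. Being anti-self-dual, $\eta$ is therefore closed and coclosed at each time.

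It remains to improve the decay. A closed anti-self-dual form satisfies the refined Kato inequality $|\nabla\eta|^2\ge\frac32|\nabla|\eta||^2$ \cite{Se}. By the Bochner formula and (A2), the function $v=|\eta|^{1/2}$ satisfies
$$(\Delta+C\rho^{-3})v\ge0\quad\text{where }v>0 .$$
For $0<\beta<1$ we have $\Delta\rho^{-\beta}=\beta(\beta-1)\rho^{-\beta-2}+O(\rho^{-\beta-3})$. Hence there is an $R$ such that, for all $K,\varepsilon>0$, the function
$$\psi=K\rho^{-7/8}+\varepsilon\rho^{-\delta/4}$$
satisfies $(\Delta+C\rho^{-3})\psi<0$ on $\{\rho\ge R\}$. Choose $K$ with $v\le K\rho^{-7/8}$ on $\{\rho=R\}$. The quotient $v/\psi$ tends to zero at infinity and has no positive interior maximum, so $v\le\psi$. Letting $\varepsilon\to0$ gives $|\eta|\le C\rho^{-7/4}$.

Since $A$ has cubic volume growth, $\eta$ is an $L^2$ harmonic form. It vanishes by (A3).
\end{proof}

\end{document}
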